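\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Ler}{\mathbb P}
\newcommand{\Com}{\mathsf C}
\newcommand{\Str}{\mathsf S}
\newcommand{\Bs}{\mathsf B}
\newcommand{\Cl}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\title[Planar ideal MHD with H\"older data]{Planar ideal MHD below the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove local existence, uniqueness and continuous dependence for ideal
incompressible magnetohydrodynamics on $\R^2$ with initial data that are only
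H\"older continuous. The magnetic field must be bounded away from zero and the
H\"older exponent must be close to $1$. The data may be large, and their
vorticity and current need not be measures. A solution continues, and stays
smooth if it starts smooth, as long as a fixed H\"older norm of order less than
one is bounded and the magnetic field stays away from zero. The proof treats
field lines as strings driven by the pressure, and shows that Alfv\'en wave
packets grow polynomially, rather than exponentially, in the Lipschitz norm of
the flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for ideal incompressible
magnetohydrodynamics in the plane,
\begin{equation}\label{eq:mhd}\tag{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v-B\cdot\nabla B+\nabla p=0,\\
\partial_tB+v\cdot\nabla B-B\cdot\nabla v=0,\\
\Div v=\Div B=0.
\end{cases}
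\end{equation}
With the Els\"asser fields $Z^\pm:=v\pm B$ and the Alfv\'en derivatives
$\mathcal A^\pm:=\partial_t+Z^\pm\cdot\nabla$, the system becomes
$\mathcal A^\mp Z^\pm=-\nabla p$.

Our fields are bounded and need not decay. Let $\Ler$ be the Leray projector.
The low-frequency part of $\Ler\partial_j$ has an integrable kernel, so this
operator acts on bounded functions. A \emph{weak solution} is a pair of
divergence-free fields $Z^\pm\in C([0,T];L^\infty)$ with
\begin{equation}\label{eq:weak}
 \partial_tZ^\pm+\Ler\Div(Z^\pm\otimes Z^\mp)=0\quad\text{in }\mathcal D' .
\end{equation}
This is the usual notion, with the pressure normalised by
$\nabla p=\nabla\mathrm R_i\mathrm R_j(Z^+_iZ^-_j)$, where $\mathrm R_i$ are the
Riesz transforms. It covers periodic solutions and finite-energy perturbations
of a constant field.

Here is a short form of the result. The precise version is in \S\ref{ssec:main}.

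\begin{theorem}[H\"older data]
There are $\beta_0<\alpha_0<1$ with the following property. If
$v_0,B_0\in C^{\alpha_0}(\R^2)$ are divergence free and $\inf|B_0|>0$, then for
some $T>0$ the system \eqref{eq:mhd} has exactly one weak solution in
$L^\infty(0,T;C^{\beta_0})$ with these data.
\end{theorem}

\textbf{Notation.} For $s<1$ we write $C^s=B^s_{\infty,\infty}(\R^2)$. The
Littlewood--Paley projections are $P_N$, $N=1,2,4,\dots$, with $P_1$ the
low-frequency piece. We set $f_K:=P_{\le K}f=\varphi_K*f$, with $\varphi$ even.
We use $u^\perp=(-u_2,u_1)$, $u\times w=u^\perp\cdot w$ and
$\Div(f\otimes Z)=\partial_j(Z_jf)$. A field is \emph{smooth} if all its spatial
derivatives are bounded. A \emph{trajectory} of $Z$ is a solution of
$\dot\gamma=Z(t,\gamma)$. Throughout,
\[
 \beta=1-\eps,\qquad 0<\eps\le10^{-3},\qquad \beta_0:=1-10^{-3},
\]
and $\Cl_\beta(M,T)$ is the set of weak solutions on $[0,T]$ with
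\[
 \sup_t\|Z^\pm(t)\|_{C^\beta}\le M,\qquad \inf_{t,x}|B|\ge M^{-1}.
\]
Implicit constants depend on the exponents, on $M$, and on an upper bound for
$T$. They never depend on the frequencies $N$ and $K$.\\

\textbf{Relation to the classical theory and to earlier work.}
The classical local theory of \eqref{eq:mhd} needs a Lipschitz bound on $v$ and
$B$; see \cite{MY} for a Besov version. It applies equally when $B=0$. That a
nonzero field improves the dynamics was shown by Bardos, Sulem and Sulem
\cite{BSS}, who obtained global $C^{1,\alpha}$ solutions near a strong constant
field.

Zhang \cite{Zhang} found that the same null structure lowers the regularity
needed in a Lagrangian formulation. Giardi \cite{Giardi} then proved Eulerian
existence and uniqueness on $\R^n$ for constant $B_0\neq0$ and $v_0\in H^s$,
$s>(n+1)/2$. In that range $\nabla v$ can be unbounded. It is still a function,
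square integrable along the field and bounded across it, and the flow is
bi-Lipschitz. The paper \cite{Giardi} asks about variable initial fields and
the maximal lifespan. It also proposes to view MHD with a nonvanishing field as
Euler in $n-1$ dimensions combined with Alfv\'en waves.

For $n=2$ the transverse Euler equation is trivial, which suggests that a full
derivative may not be needed. We prove that this is so. Our data need not have
a gradient in any $L^p$, or even in the space of measures. To our knowledge, no
existence and uniqueness theorem for general data with less than one derivative
was available for the ideal MHD or Euler equations. Our theorem does not contain
the planar case of \cite{Giardi}, since $H^s\not\subset C^\alpha$ for
$s<1+\alpha$.

Both structural hypotheses are needed. Choi \cite{Choi} has constructed two
finite-energy solutions of the planar Euler equation with the same data and
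with vorticity in $C_tL^p$ for every finite $p$. Their velocities belong to
$C_tC^\alpha$ for every $\alpha<1$. So our theorem is false for $B_0=0$. Adding
the constant field $B=e_3$ to these solutions shows that it is also false on
$\R^3$, even with constant $B_0\ne0$. For the flexibility of three-dimensional
MHD below $C^{1/3}$, see Giardi and Sz\'ekelyhidi \cite{GS}. These results are
not used in our proofs.

\subsection{The main result}\label{ssec:main}

\begin{theorem}[well-posedness below the Lipschitz threshold]\label{thm:main}
Let $1-10^{-6}\le\alpha<1$ and put $\alpha':=1-10^3(1-\alpha)\ge\beta_0$. Let
$v_0,B_0\in C^\alpha(\R^2)$ be divergence free, with $\inf|B_0|>0$. There are a
time $T_*\in(0,\infty]$, bounded below in terms of $\alpha$,
$\|(v_0,B_0)\|_{C^\alpha}$ and $\inf|B_0|$, and a weak solution on $[0,T_*)$
with these data, such that:
\begin{enumerate}
\item $v,B\in C([0,T_*);C^{\alpha'})$, and $\inf_x|B(t,x)|>0$ for $t<T_*$;
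\item the trajectories of $v$ are unique and form a flow of area-preserving
homeomorphisms, which carries the integral curves of $B_0$ to those of $B(t)$;
\item for $T<T_*$, every weak solution in $L^\infty(0,T;C^{\beta_0})$ with the
same data coincides with $(v,B)$;
\item if $T<T_*$ and a sequence of divergence-free data, bounded in $C^\alpha$,
converges uniformly to $(v_0,B_0)$, then the corresponding solutions eventually
exist on $[0,T]$ and converge to $(v,B)$ in $C([0,T];C^{\alpha'})$;
\item if $T_*<\infty$, then
\[
 \sup_{t<T_*}\Big(\|(v,B)(t)\|_{C^{\beta_0}}
 +\big\||B(t)|^{-1}\big\|_{L^\infty}\Big)=\infty .
\]
If the data are smooth, the solution is smooth on all of $[0,T_*)$.
\end{enumerate}
\end{theorem}

By uniqueness, periodic data give periodic solutions, so the theorem also holds
on the torus. Clause (5) is of interest already for smooth solutions. The
criterion of Caflisch, Klapper and Steele \cite{CKS} says that vorticity and
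current cannot both stay bounded at a singularity. Clause (5) says that, unless
the magnetic field degenerates, a norm of order strictly less than one must
blow up.

\subsection{Overview of the proof}

A $C^{1-\eps}$ solution truncated at frequency $K$ has Lipschitz norm
$\Lambda=K^\eps$. Gronwall's inequality then costs $e^{C\Lambda}$, which is
useless. We replace this factor by a power of $\Lambda$, and then improve the
power.\\

\textbf{Strings.} Field lines are level sets of a $C^1$ flux function. Each of
them sweeps out a surface $X(t,\theta)$ solving
$(\partial_t^2-\partial_\theta^2)X=-\nabla p(t,X)$. This is the Lagrangian wave
equation of \cite{Zhang,Giardi}. Its right-hand side is not Lipschitz in $X$.
Nevertheless, the difference of two strings obeys a linear estimate
(Proposition~\ref{prop:two}). Its normal component is fixed by conservation of
flux. Its tangential component only feels the derivative of $p$ along the
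string. The resulting products are two-parameter Young integrals
\cite{Young,Towghi}, a tool used for one-dimensional wave equations in
\cite{QT}. The use of the Hamiltonian to get unique trajectories for a
continuous planar field goes back at least to \cite{BD}.\\

\textbf{Wave packets.} We test the equation for $Z^+$ against solutions $g$ of
$\partial_tg+\Ler(Z^-_K\cdot\nabla g)=0$. Proving H\"older bounds by evolving
test functions is an idea of Kiselev and Nazarov \cite{KN}. The operator
$\Ler B_K\cdot\nabla$ commutes with this evolution up to terms of low order.
This reflects the Gauss equation for the group of area-preserving maps, compare
\cite{Mis}. Hence $B_K\cdot\nabla g$ does not grow. In the plane, this
derivative and the vorticity determine $\nabla g$, as in the theory of vortex
patches \cite{Chemin}. Moreover, $\curl g/|B_K|$ is forced only by
$B_K\cdot\nabla g$. The system is triangular, so the growth is polynomial in
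$\Lambda$.\\

\textbf{Uniqueness and existence.} For two solutions with the same data, the
string estimate bounds the distance between their flows by the $C^{-1/8}$ norm
of their difference. The packets then bound the $C^{-1/16}$ norm by the
$C^{-1/8}$ norm. This gain gives uniqueness.

For existence, a loss of $C\eps$ derivatives would not close a bootstrap in
$C^{1-\eps}$. However, the packets only see time averages of $\nabla Z^-_K$
along trajectories. For data in $C^{1-\eps^2}$, the string estimate bounds these
averages by $K^{11\eps^2}$. The loss becomes $C\eps^2$, and the bootstrap
closes.

\subsection{What remains open}

The exponents in Theorem~\ref{thm:main} come from crude bookkeeping, and we do
not know the optimal ones. We do not prove that the solution stays in
$C^\alpha$. We expect some loss to be unavoidable, because a rough shear
displaces neighbouring parts of an Alfv\'en wave by different amounts. We also
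do not know whether the H\"older norm can be removed from clause (5). The
three-dimensional continuation problem raised in \cite{Giardi} is not addressed
here.

\section{Ideal MHD as a Family of Strings}\label{sec:strings}

\textbf{Commutators.} For a divergence-free field $Z$, set
\[
 \Com_Zg:=\Ler\partial_j(Z_jg)-Z_j\Ler\partial_jg,\qquad
 \Str_K(g,Z):=(g\otimes Z)_K-g_K\otimes Z_K .
\]
If $g$ is divergence free, then $\Com_Zg=\Com_gZ$ is a gradient. If $g$ is a
gradient, then $\Com_Zg=\Ler\Div(g\otimes Z)$. For a solution of
\eqref{eq:weak} we have $\nabla p=\Com_{Z^-}Z^+$. The following bounds are
standard; see \cite[Chapter~2]{BCD}, and \cite{CET} for \eqref{eq:cet}.

\begin{lemma}[bilinear estimates]\label{lem:bil}
Let $0<\nu<1$, $-\nu<s<1$, and let $Z$ be divergence free. Then
\begin{align}
 \|\Com_Zg\|_{B^{\nu+s-1}_{m,\infty}}
 &\lesssim\|Z\|_{C^\nu}\|g\|_{B^s_{m,\infty}},\qquad m\in\{2,\infty\},
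 \label{eq:com}\\
 \|\Str_K(g,Z)\|_\infty&\lesssim K^{-\nu-s}\|Z\|_{C^\nu}\|g\|_{C^s}.
 \label{eq:cet}
\end{align}
If in addition $s<0$, $g$ is divergence free, and $\mathsf T$ is a Fourier
multiplier with smooth symbol of order $-1$, then
\begin{equation}\label{eq:neg}
 \|g\otimes Z\|_{C^s}+\|[\mathsf T,Z\cdot\nabla]g\|_{C^{\nu+s}}
 +\|\mathsf T(g\cdot\nabla Z)\|_{C^{\nu+s}}\lesssim\|Z\|_{C^\nu}\|g\|_{C^s}.
\end{equation}
\end{lemma}

\begin{proof}
Normalise the norms, decompose both factors dyadically, and consider the output
at frequency $N$. If $g$ has frequency about $N$ and $Z$ has lower frequency,
commuting $Z$ with a multiplier gains
$N^{-1}\|\nabla Z_N\|_\infty\lesssim N^{-\nu}$. If $Z$ has frequency about $N$
and $g$ has lower frequency, use $\|P_NZ\|_\infty\lesssim N^{-\nu}$ together
with $\|\nabla g_N\|_m\lesssim N^{1-s}$, or with
$\|g_N\|_\infty\lesssim N^{-s}$ when $s<0$. If both have frequency
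$N'\gtrsim N$, write the transport terms in divergence form and sum
$(N')^{-\nu-s}$. This gives \eqref{eq:com} and \eqref{eq:neg}. The same three
cases with $N=K$ give \eqref{eq:cet}, because pairs of frequencies much smaller
than $K$ cancel.
\end{proof}

Let $Z^\pm\in\Cl_\beta(M,T)$. The equation bounds $\partial_tZ^\pm$ in
$C^{\beta-1}$. By interpolation,
\begin{equation}\label{eq:time}
 \|Z^\pm(t)-Z^\pm(t')\|_{C^{\beta-\mu}}\lesssim|t-t'|^\mu,\qquad0\le\mu\le1 .
\end{equation}
Combining this with \eqref{eq:com} and the symmetry of $\Com$ gives
\begin{equation}\label{eq:pressure}
 \sup_t\|\nabla p\|_{C^{2\beta-1}}\lesssim1,\qquad
 \|Z^\pm\|_{C^\mu_{t,x}}+\|\nabla p\|_{C^\mu_{t,x}}\lesssim1
 \quad(0<\mu<2\beta-1).
\end{equation}

\textbf{The flux function.} Choose $\psi$ with $\nabla\psi=B^\perp$. The
induction equation says that $\partial_t\psi+v\cdot\nabla\psi$ depends only on
$t$, and we normalise it to be zero. Then $\psi$ is $C^1$ in $(t,x)$ and
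$\mathcal A^\pm\psi=0$. A \emph{string} is a $C^1$ map
$X:[0,T]\times\R\to\R^2$ with
\[
 \partial_tX=v(t,X),\qquad\partial_\theta X=B(t,X).
\]
We use the null coordinates $t=a+b$, $\theta=a-b$, so that
$\partial_a=\partial_t+\partial_\theta$ and
$\partial_b=\partial_t-\partial_\theta$.

\begin{lemma}[strings]\label{lem:strings}
Let $Z^\pm\in\Cl_\beta(M,T)$.
\begin{enumerate}
\item[(i)] Each point of $[0,T]\times\R^2$ lies on a string, unique up to
translation in $\theta$. The function $\psi$ is constant on it. If $x$ is at a
small distance $h$ from $X(t,\theta)$ and $\psi(t,x)=\psi(t,X(t,\theta))$, then
$x=X(t,\theta')$ with $|\theta'-\theta|\lesssim h$.
\item[(ii)] The trajectories of $v$ and $Z^\pm$ are unique. They are the curves
$X(t,\theta_0)$ and $X(t,\theta_0\pm t)$. The three flows consist of
area-preserving homeomorphisms.
\item[(iii)] Every string satisfies
\begin{equation}\label{eq:wave}
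 X_a=Z^+(t,X),\qquad X_b=Z^-(t,X),\qquad X_{ab}=-\nabla p(t,X).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
In any spacetime ball of small radius, depending only on $M$, we have
$B_1\gtrsim1$ after a rotation. There $(t,x_1,y)$, with $y=\psi$, are $C^1$
coordinates, which we call a \emph{flux chart}. The area element is
$\rho\,dx_1dy$ with $\rho=1/B_1$. The fields $\partial_t+v\cdot\nabla$ and
$B\cdot\nabla$ become $\partial_t+v_1\partial_{x_1}$ and $B_1\partial_{x_1}$.

The first of these preserves volume, so
$\partial_t\rho+\partial_{x_1}(\rho v_1)=0$ in distributions. By continuity this
holds for every fixed $y$. Hence each level surface of $\psi$ carries a $C^1$
function $\theta$ with
\[
 d\theta=\rho\,(dx_1-v_1dt).
\]
In the $C^1$ coordinates $(t,\theta)$ on that surface, the two fields are
$\partial_t$ and $\partial_\theta$. Every integral curve of either field, or of
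$\mathcal A^\pm$, preserves $\psi$. So these curves are unique, and the two flows
commute. They are complete because $v$ and $B$ are bounded. This proves (i) and
the first part of (ii).

By uniqueness of trajectories and Arzel\`a--Ascoli, the flows of the mollified
fields and their inverses converge locally uniformly. The limits are therefore
area-preserving homeomorphisms. Finally, \eqref{eq:cet} gives
\[
 \mathcal A^-Z^+_K=-\nabla p_K-\Div\Str_K(Z^+,Z^-)+(Z^--Z^-_K)\cdot\nabla Z^+_K
 =-\nabla p_K+O(K^{1-2\beta}).
\]
Integrating along a trajectory of $Z^-$ and letting $K\to\infty$ proves (iii).
\end{proof}

\section{The Two-String Estimate}\label{sec:two}

Fix $\frac12<\mu<2\beta-1$ and let
$\Delta:=\{0\le t\le T,\ |\theta|\le T-t\}$. For a rectangle
$Q=[a,a']\times[b,b']\subset\Delta$, let $|Q|=(a'-a)(b'-b)$ and
\[
 f(Q):=f(a',b')-f(a',b)-f(a,b')+f(a,b).
\]
We call $c=(a,b)$ the lower corner of $Q$. Let $[f]_1$ be the $C^\mu(\Delta)$
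seminorm and put $[f]_2:=\sup_Q|f(Q)|/|Q|^\mu$. Cauchy data are measured by
\[
 e_f(t):=\sup_\theta|f(t,\theta)|+\sup_J|J|^{-\mu}
 \Big(\Big|\int_Jf_a\,d\theta\Big|+\Big|\int_Jf_b\,d\theta\Big|\Big),
\]
where $\theta$ and the intervals $J$ range over the section of $\Delta$ at time
$t$.

\begin{lemma}[calculus on null rectangles]\label{lem:young}
Let $T\le1$, let $f\in C^1(\Delta)$ have continuous mixed derivative $f_{ab}$,
and let $[g]_1+[g]_2\le1$. Then, for every $Q$ with lower corner $c$,
\begin{align}
 \|f\|_{C^\mu(\Delta)}+\sup_te_f(t)&\lesssim e_f(0)+T^\mu[f]_2,\label{eq:Y1}\\
 \Big|\iint_Qg\,f_{ab}\,da\,db-g(c)f(Q)\Big|&\lesssim T^\mu[f]_2|Q|^\mu,
 \label{eq:Y2}\\
 |(fg)(Q)-g(c)f(Q)|&\lesssim\|f\|_{C^\mu(\Delta)}|Q|^\mu.\label{eq:Y3}
\end{align}
\end{lemma}

\begin{proof}
A triangle with a horizontal base and two null sides of length $\ell$ is a union
of $2^j$ squares of side $2^{-j-1}\ell$, $j\ge0$. As $2\mu>1$, the integral of
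$f_{ab}$ over it is $O(\ell^{2\mu}[f]_2)$. Now consider the integral of $f_a$
over a horizontal or null segment whose $a$-projection has length $\ell$. It
differs from the corresponding integral at $t=0$ by integrals of $f_{ab}$ over
at most two such triangles and one rectangle with sides $\ell$ and at most $T$.
The same holds for $f_b$. Any two points of $\Delta$ are joined by two null
segments in $\Delta$, so \eqref{eq:Y1} follows.

For \eqref{eq:Y2}, divide $Q$ into $2^i\times2^j$ equal cells. Let $I_{ij}$ be
the sum over the cells $Q'$ of $f(Q')$ times the value of $g$ at the lower
corner of $Q'$. Then $I_{00}=g(c)f(Q)$, and $I_{ij}$ tends to the integral as
$i,j\to\infty$. Each cell contributes $g(Q'')f(Q''')$ to the mixed difference of
$I_{ij}$, where $Q''$ and $Q'''$ are two opposite quarters of the cell. Hence
\[
 |I_{i+1,j+1}-I_{i+1,j}-I_{i,j+1}+I_{ij}|
 \lesssim2^{(i+j)(1-2\mu)}[f]_2|Q|^{2\mu}.
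\]
Similarly $|I_{i+1,0}-I_{i0}|+|I_{0,i+1}-I_{0i}|\lesssim
2^{i(1-2\mu)}T^\mu[f]_2|Q|^\mu$. Summing proves \eqref{eq:Y2}.

Indexing the corners of $Q$ by $\{0,1\}^2$, we have
\[
 (fg)(Q)=g_{00}f(Q)+f_{11}g(Q)+(g_{10}-g_{00})(f_{11}-f_{10})
 +(g_{01}-g_{00})(f_{11}-f_{01}),
\]
which gives \eqref{eq:Y3}.
\end{proof}

\begin{proposition}[comparison of two strings]\label{prop:two}
Let $X$ and $\tilde X$ be strings of two solutions
$Z^\pm,\tilde Z^\pm\in\Cl_\beta(M,T)$, which may coincide. Put
\[
 \xi:=\tilde X-X,\qquad H:=\tilde\psi(t,X),\qquad\delta p:=\tilde p-p,\qquad
 d:=e_\xi(0)+[H]_2+\sup_t\|\nabla\delta p\|_{C^{\mu-1}} .
\]
Then $\|\xi\|_{C^\mu(\Delta)}+\sup_te_\xi(t)\lesssim d$.
\end{proposition}

\begin{proof}
The conclusion controls the data norm at later times. We can therefore cover
$\Delta$ by boundedly many small triangles and iterate, so we may assume that
$T$ is small. Set $\mathcal N:=d+\|\xi\|_{C^\mu(\Delta)}$ and
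$\mathsf t:=\tilde X_\theta=\frac12(\tilde X_a-\tilde X_b)$. By \eqref{eq:wave}
and \eqref{eq:pressure},
\[
 |\mathsf t|\simeq1,\qquad[\mathsf t]_1+[\mathsf t]_2\lesssim1,\qquad
 [\xi]_2<\infty .
\]
For the bound on $[\mathsf t]_2$, note that $\tilde X_a(Q)$ is the integral in
$b$ of an increment in $a$ of $-\nabla\tilde p(t,\tilde X)$, and symmetrically
for $\tilde X_b(Q)$. We claim that, for every rectangle $Q\subset\Delta$,
\begin{equation}\label{eq:claim}
 |\xi(Q)|\lesssim(\mathcal N+T^\mu[\xi]_2)|Q|^\mu .
\end{equation}

\emph{Small rectangles.} Suppose $|Q|\le\mathcal N$. Interpolating between
$C^{\mu-1}$ and $C^\mu$ gives $\|\nabla\delta p\|_\infty\lesssim d^\mu$. Thus
$|\xi_{ab}|\lesssim|\xi|^\mu+d^\mu\lesssim\mathcal N^\mu$, and
$|\xi(Q)|\lesssim\mathcal N^\mu|Q|\le\mathcal N|Q|^\mu$. From now on let
$\mathcal N\le|Q|\le1$.

\emph{The tangential component.} By \eqref{eq:wave},
\[
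 \mathsf t\cdot\xi_{ab}
 =-\tilde X_\theta\cdot\nabla\tilde p(\tilde X)
  +(X_\theta+\xi_\theta)\cdot\nabla p(X)=\partial_\theta F,
\]
where
\[
 F:=-\delta p(\tilde X)-\xi\cdot\int_0^1\nabla p(X+\lambda\xi)\,d\lambda
 +\int_0^\theta\nabla p(X)\cdot\xi_\theta\,d\theta' .
\]
At each time, the $C^\mu$ seminorm of $F$ in $\theta$ is $O(\mathcal N)$. For the
last term this is Young's inequality \cite{Young},
\[
 \Big|\int_{\theta_1}^{\theta_2}(g-g(\theta_1))\,df\Big|
 \lesssim[g]_{C^\mu}[f]_{C^\mu}|\theta_2-\theta_1|^{2\mu}.
\]
If $Q$ has sides $\ell\le\ell'$, its horizontal sections have length at most
$2\ell$ and it spans a time at most $2\ell'$. So
$|\iint_Q\partial_\theta F|\lesssim\mathcal N\ell^\mu\ell'\le\mathcal N|Q|^\mu$.
By \eqref{eq:Y2}, the component $\mathsf t(c)\cdot\xi(Q)$ obeys
\eqref{eq:claim}.

\emph{The normal component.} The function $\tilde\psi(t,\tilde X)$ is constant
and $\nabla\tilde\psi(t,\tilde X)=\mathsf t^\perp$. Taylor's formula gives
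\[
 \mathsf t\times\xi=\text{const}-H+O(\mathcal N^{1+\beta}).
\]
Since $\mathcal N^{1+\beta}\le\mathcal N|Q|^\mu$, we get
$|(\mathsf t\times\xi)(Q)|\lesssim\mathcal N|Q|^\mu$. By \eqref{eq:Y3} the same
bound holds for $\mathsf t(c)\times\xi(Q)$. This proves \eqref{eq:claim}.

For small $T$, \eqref{eq:claim} gives $[\xi]_2\lesssim\mathcal N$. By
\eqref{eq:Y1}, $\mathcal N\lesssim d+T^\mu[\xi]_2$. Hence
$\mathcal N+[\xi]_2\lesssim d$, and \eqref{eq:Y1} completes the proof.
\end{proof}

The next statement is the source of the improved exponent. The power of $h$
depends on the regularity of the data, and not on $\beta$.

\begin{corollary}[separation of trajectories]\label{cor:traj}
Let $Z^\pm\in\Cl_\beta(M,T)$ with $\|Z^\pm(0)\|_{C^\alpha}\le M$, where
$\beta\le\alpha<1$. Let $\Gamma,\Gamma'$ be trajectories of $Z^-$ that are at
distance $h$ at some time $t_1$. Then
\[
 |(\Gamma'-\Gamma)(t)-(\Gamma'-\Gamma)(t')|\lesssim h^{\alpha^2}|t-t'|^\mu,
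 \qquad t,t'\in[0,T].
\]
\end{corollary}

\begin{proof}
We may assume that $h$ is small. Write $\Gamma(t)=X(t,T-t)$ for a string $X$.
The constant values of $\psi$ on $\Gamma$ and $\Gamma'$ differ by $O(h)$. So
there is a string $\tilde X$, on the same level of $\psi$ as $\Gamma'$, with
$|\tilde X(0,T)-X(0,T)|\lesssim h$.

In a flux chart at time $0$, the two field lines are graphs at distance $O(h)$.
They are parametrised by $\theta=\int\rho\,dx_1$, and their densities $\rho$
differ by $O(h^\alpha)$. Passing through boundedly many charts gives
$|\xi(0,\theta)|\lesssim h^\alpha$ for $|\theta|\le T$. By \eqref{eq:wave},
$e_\xi(0)\lesssim h^{\alpha^2}$. Here $H$ is constant and $\delta p=0$, so
Proposition~\ref{prop:two} yields
$\|\xi\|_{C^\mu(\Delta)}\lesssim h^{\alpha^2}$.

In particular $\Gamma'(t_1)$ is within $O(h^{\alpha^2})$ of
$\tilde X(t_1,T-t_1)$. By Lemma~\ref{lem:strings},
$\Gamma'(t)=\tilde X(t,T-t+\lambda)$ for a constant
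$|\lambda|\lesssim h^{\alpha^2}$. Therefore
\[
 \Gamma'(t)-\Gamma(t)=\xi(t,T-t)
 +\int_0^\lambda B\big(t,\tilde X(t,T-t+\theta)\big)\,d\theta ,
\]
and \eqref{eq:pressure} bounds the $C^\mu$ norm of the last term by
$C|\lambda|$.
\end{proof}

\section{Wave Packet Estimates}\label{sec:packets}

Let $Z^\pm\in\Cl_\beta(M,T)$. For a large dyadic $K$ we write
\[
 Z:=Z^-_K,\qquad\Bs:=B_K,\qquad D:=\partial_t+Z\cdot\nabla,\qquad
 \Lambda:=K^\eps,\qquad r:=D\Bs-\Bs\cdot\nabla Z .
\]
The field $r$ is divergence free. Mollifying
$\partial_tB+\Div(B\otimes Z^--Z^-\otimes B)=0$ and using \eqref{eq:cet}, we find
\begin{equation}\label{eq:moll}
 |\Bs|\simeq1,\qquad|\nabla Z|+|\nabla\Bs|+|D\Bs|\lesssim\Lambda,\qquad
 |r|\lesssim K^{-1+2\eps}.
\end{equation}

\subsection{Averages of the velocity gradient}

For $0<\kappa\le\eps$, we say that $(\mathrm H_\kappa)$ holds if
\[
 \Big|\int_I\nabla Z(t,\gamma(t))\,dt\Big|\lesssim L\,|I|,\qquad L:=K^\kappa,
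\]
for all $K$, all trajectories $\gamma$ of $Z$, and all intervals
$I\subset[0,T]$ of length $\Lambda^{-3}$. By \eqref{eq:moll},
$(\mathrm H_\eps)$ always holds.

\begin{lemma}[improved averages]\label{lem:H}
If $\|Z^\pm(0)\|_{C^\alpha}\le M$ with $1-\eps^2\le\alpha<1$, then
$(\mathrm H_\kappa)$ holds with $\kappa=11\eps^2$.
\end{lemma}

\begin{proof}
Let $\tau=\Lambda^{-3}$ and $I=[t_1,t_1+\tau]$. For $y\in\R^2$ let $\Gamma_y$ be
the trajectory of $Z^-$ with $\Gamma_y(t_1)=\gamma(t_1)+y$. Put
$\varrho=|y|+K^{-1}$ and $w=\Gamma_y-\gamma-y$. Then $w(t_1)=0$ and
\[
 |\dot w|\lesssim(\varrho+|w|)^\beta\le\Lambda(\varrho+|w|).
\]
Since $\tau\Lambda\le1$, we get first $|w|\lesssim\varrho$ and then
$|w|\lesssim\tau\varrho^\beta$ on $I$. So replacing $\gamma+y$ by $\Gamma_y$
changes $Z^-$ by $O(\tau^\beta\varrho^{\beta^2})$.
Corollary~\ref{cor:traj} with $\mu=1-3\eps$ now gives
\[
 \Big|\int_I\big(Z^-(t,\gamma+y)-Z^-(t,\gamma)\big)\,dt\Big|
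 \lesssim|y|^{\alpha^2}\tau^\mu+\tau^{1+\beta}\varrho^{\beta^2}.
\]
Integrate in $y$ against $\nabla\varphi_K$, which has mean zero. This yields
\[
 \Big|\int_I\nabla Z(t,\gamma)\,dt\Big|
 \lesssim\tau\big(K^{1-\alpha^2+9\eps^2}+K^{1-\beta^2-3\eps\beta}\big).
\]
Finally $1-\alpha^2\le2\eps^2$ and $1-\beta^2\le2\eps\le3\eps\beta$.
\end{proof}

For the rest of the section we assume $(\mathrm H_\kappa)$. We use it through
the following inequality. If $F$ is Lipschitz on an interval $J\subset[0,T]$ and
$t_0\in J$, then
\begin{equation}\label{eq:avg}
 \Big|\int_J\nabla Z(t,\gamma(t))F(t)\,dt\Big|
 \lesssim L\int_J|F|\,dt+\Lambda^{-2}\Big(|F(t_0)|+\int_J|\dot F|\,dt\Big).
\end{equation}
To prove it, split $J$ into intervals of length $\Lambda^{-3}$ and one shorter
interval. On each full interval, freeze $F$ at a point where $|F|$ is minimal.
On the shorter one use $|\nabla Z|\lesssim\Lambda$.

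\subsection{Polynomial bounds}

We write $\nabla Z\star F$ for any bilinear expression in $\nabla Z$ and $F$
whose coefficients are smooth functions of $\Bs$. When \eqref{eq:avg} is applied
to such a term, these coefficients are included in $F$. The next lemma is
algebraic. It holds for any smooth divergence-free $Z,\Bs$ with $|\Bs|\simeq1$.
In particular it applies to $Z^-,B$ when the solution is smooth, and then $r=0$.

\begin{lemma}[triangular structure]\label{lem:ident}
\leavevmode
\begin{enumerate}
\item[(i)] If $D\chi=0$ and $\mathsf n:=\Bs^\perp/|\Bs|^2$, then
\[
 D(\Bs\cdot\nabla\chi)=r\cdot\nabla\chi,\qquad
 D(\mathsf n\cdot\nabla\chi)=\nabla Z\star(\Bs\cdot\nabla\chi)
 +O(|r||\nabla\chi|).
\]
\item[(ii)] If $\Div g=0$ and $Dg=-\nabla q+h$, then
\begin{equation}\label{eq:vort}
 D\Big(\frac{\curl g}{|\Bs|}\Big)=\nabla Z\star(\Bs\cdot\nabla g)
 +O(|r||\nabla g|)+\frac{\curl h}{|\Bs|}.
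\end{equation}
\item[(iii)] If $\Div g=0$ and $\partial_tg+\Ler\Div(g\otimes Z)=0$, then
$G:=\Ler\Div(g\otimes\Bs)=\Bs\cdot\nabla g+\Com_{\Bs}g$ solves
\begin{equation}\label{eq:G}
 \partial_tG+\Ler\Div(G\otimes Z)=[\Com_Z,\Com_{\Bs}]g+\Ler\Div(g\otimes r).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first identity follows from $[D,\Bs\cdot\nabla]=r\cdot\nabla$. Next,
$D(\mathsf n\cdot\nabla\chi)=(D\mathsf n-\mathsf n\cdot\nabla Z)\cdot\nabla\chi$,
and the vector in parentheses is linear in $(\nabla Z,r)$. Differentiating
$\Bs\times\mathsf n=1$ and using $\Div Z=0$ gives
$\Bs\times(D\mathsf n-\mathsf n\cdot\nabla Z)=-r\times\mathsf n$. So this vector
is parallel to $\Bs$, up to $O(|r|)$.

(ii) At a given point, rotate the axes so that $\Bs=|\Bs|e_1$. Using
$\Div Z=\Div g=0$ and $\partial_2g_1=\partial_1g_2-\curl g$, we find
\begin{align*}
 D\curl g-\curl h&=-\partial_1Z_j\partial_jg_2+\partial_2Z_j\partial_jg_1\\
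 &=\partial_1Z_1\curl g-2\partial_1Z_1\partial_1g_2
 +(\partial_1Z_2+\partial_2Z_1)\partial_1g_1 .
\end{align*}
Also $D|\Bs|=|\Bs|\partial_1Z_1+r_1$. After division by $|\Bs|$ the terms
$\partial_1Z_1\curl g$ cancel. The remaining terms equal
$-2|\Bs|^{-3}(S\Bs)\times(\Bs\cdot\nabla g)$, where $S$ is the symmetric part of
$\nabla Z$.

(iii) We have $Dg=-\Com_Zg$, and hence
$D(\Bs\cdot\nabla g)=-\Bs\cdot\nabla\Com_Zg+r\cdot\nabla g$. Every term is a
divergence, so we may apply $\Ler$. Substitute
$\Bs\cdot\nabla g=G-\Com_{\Bs}g$ in the transport term. Since $\Com_Zg$ and
$\Com_{\Bs}g$ are gradients,
$\Ler\Div(\Com_Zg\otimes\Bs)=\Com_{\Bs}\Com_Zg$ and
$\Ler\Div(\Com_{\Bs}g\otimes Z)=\Com_Z\Com_{\Bs}g$. This gives \eqref{eq:G}.
\end{proof}

We now consider the linear equation
\begin{equation}\label{eq:dual}
 Dg=-\nabla q,\qquad\Div g=0,\qquad q=\mathrm R_i\mathrm R_j(Z_ig_j).
\end{equation}
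Since $Z$ is smooth, it is well posed in every $H^k$, in both time directions.
Its propagator is unitary on divergence-free fields in $L^2$.

\begin{proposition}[polynomial growth]\label{prop:poly}
Let $K$ be large and $t,t_0\in[0,T]$.
\begin{enumerate}
\item[(i)] If $D\chi=0$, then
$|\nabla\chi(t,\gamma(t))|\lesssim L|\nabla\chi(t_0,\gamma(t_0))|$ on every
trajectory $\gamma$ of $Z$.
\item[(ii)] Solutions of \eqref{eq:dual} satisfy
$\|g(t)\|_{\dot H^{\pm1}}\lesssim L^2\|g(t_0)\|_{\dot H^{\pm1}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $u$ be the supremum of $|\nabla\chi|$ on $\gamma$, and $u_0$ its value at
$t_0$. By Lemma~\ref{lem:ident}(i),
$|\Bs\cdot\nabla\chi|\lesssim u_0+K^{-1+2\eps}u$. Apply \eqref{eq:avg} to the
equation for $\mathsf n\cdot\nabla\chi$. Here $|\dot F|\lesssim\Lambda u$, so
\[
 u\lesssim Lu_0+(LK^{-1+2\eps}+\Lambda^{-1})u .
\]
The last term is absorbed for large $K$.

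(ii) By duality it suffices to treat $\dot H^1$, and we may take
$g(t_0)\in H^\infty$. Put $u_0=\|\nabla g(t_0)\|_2$ and
$u=\sup_t\|\nabla g\|_2$. Let $g^\flat=P_1g(t_0)$, which does not depend on $t$.
The field $g-g^\flat$ solves the same equation with source
$-\Ler(Z\cdot\nabla g^\flat)$. Hence
\[
 \|g-g^\flat\|_2\lesssim u_0,\qquad
 \|g-g^\flat\|_{H^{1/2}}\lesssim(u_0u)^{1/2}.
\]
The fields $\Com_Zg^\flat=(\Ler-1)(Z\cdot\nabla g^\flat)$ and
$\Com_{\Bs}g^\flat$ are $O(u_0)$ in $H^{1/2}$. By \eqref{eq:com}, each of
$\Com_Z,\Com_{\Bs}$ loses only $\eps$ derivatives, uniformly in $K$. Therefore
\[
 \|\Com_{\Bs}g\|_2+\|[\Com_Z,\Com_{\Bs}]g\|_2\lesssim(u_0u)^{1/2}.
\]
The $L^2$ estimate for \eqref{eq:G} now gives
\[
 \sup_t\|\Bs\cdot\nabla g\|_2\lesssim(u_0u)^{1/2}+K^{-1+2\eps}u .
\]

Since $\|\nabla^2q\|_2=\|\partial_iZ_j\partial_jg_i\|_2\lesssim\Lambda u$, we
also have $\|D(\Bs\cdot\nabla g)\|_2\lesssim\Lambda u$. Integrate
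\eqref{eq:vort} along trajectories using \eqref{eq:avg}, and take the $L^2$ norm
over the trajectories. The flow preserves area and
$\|\nabla g\|_2=\|\curl g\|_2$, so
\[
 u\lesssim L(u_0u)^{1/2}+(LK^{-1+2\eps}+\Lambda^{-1})u .
\]
For large $K$ this gives $u\lesssim L^2u_0$.
\end{proof}

\subsection{Localisation and a pointwise estimate}

Fix $(t_0,x_0)$, a unit vector $e$ and a large dyadic $N$. Let $k_N$ be the
kernel of $P_N$. The \emph{packet} $g$ is the solution of \eqref{eq:dual} with
\[
 K=N^8,\qquad g(t_0)=\Ler\big(k_N(\cdot-x_0)e\big).
\]
Its datum is $N^2$ times a fixed Schwartz function of $N(x-x_0)$.

\begin{proposition}[packets stay concentrated]\label{prop:packet}
For all $t\in[0,T]$,
\begin{equation}\label{eq:L1}
 \|g\|_1+\Lambda^{-1}\|\nabla q\|_1\lesssim N^{33\kappa}.
\end{equation}
If $S$ is a bounded tensor with frequencies $O(K)$, then
\begin{equation}\label{eq:div}
 |\langle\Div S,g\rangle|\lesssim N^{6+16\kappa}\|S\|_\infty .
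\end{equation}
\end{proposition}

\begin{proof}
Take $x_0=0$. Let $\phi\in L^2$ satisfy $\nabla\phi=g^\perp$. By
Proposition~\ref{prop:poly},
\[
 \|g\|_2\lesssim N,\qquad\|\nabla g\|_2\lesssim L^2N^2,\qquad
 \|\phi\|_2\lesssim L^2 .
\]
For a weight $\omega$, the equation and the relation
$-\Delta q=\Div(g\cdot\nabla Z)$ give
\begin{gather}
 \frac12\frac d{dt}\|\omega g\|_2^2=\int\omega(D\omega)|g|^2
 +2\int q\,\omega\,g\cdot\nabla\omega,\label{eq:wen}\\
 \|\omega\nabla q\|_2\lesssim\Lambda\|\omega g\|_2+\|q\nabla\omega\|_2 .
 \label{eq:cacc}
\end{gather}
The second line is obtained by testing the elliptic equation with $\omega^2q$.

\emph{Step 1: the far field.} The weight $\langle x\rangle^{3/2}$ belongs to the
Muckenhoupt class $A_2$. So Riesz transforms are bounded on
$L^2(\langle x\rangle^{3/2}dx)$ \cite[Chapter~V]{Stein}, and
$\|\langle x\rangle^{3/4}q\|_2\lesssim\|\langle x\rangle^{3/4}g\|_2$. Apply
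\eqref{eq:wen} and Gronwall's inequality to truncations of
$\langle x\rangle^{3/4}$, and then to truncations of $\langle x\rangle^{7/4}$.
Together with \eqref{eq:cacc} this gives
\[
 \|\langle x\rangle^{7/4}g\|_2
 +\Lambda^{-1}\|\langle x\rangle^{7/4}\nabla q\|_2\lesssim N .
\]
With $R=N^4$, Cauchy--Schwarz yields
\begin{equation}\label{eq:far}
 \int_{|x|>R}\big(|g|+\Lambda^{-1}|\nabla q|\big)\lesssim NR^{-3/4}=N^{-2}.
\end{equation}

\emph{Step 2: the near field.} Let $D\chi=0$ and
$\chi(t_0)=(N^{-2}+|x|^2)^{1/2}$. Then $|\nabla\chi|\lesssim L$ and
$\|\chi g(t_0)\|_2\lesssim1$. Set
\[
 Y:=\sup_t\|\chi g\|_2,\qquad\Phi:=L\sup_t\|\phi\|_2\lesssim L^3 .
\]
The quantity $Y$ is finite by Step 1. We have
\[
 g\cdot\nabla Z=\partial_2(\phi\,\partial_1Z)-\partial_1(\phi\,\partial_2Z),
 \qquad\Delta D\phi=\partial_i\partial_j(\phi\,\partial_iZ_j).
\]
Thus $q=\mathsf R(\phi\nabla Z)$, where $\mathsf R$ is a combination of double
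Riesz transforms, and
$\|q\|_2+\|D\phi\|_2\lesssim\Lambda\|\phi\|_2$. By \eqref{eq:cacc},
\begin{equation}\label{eq:qnear}
 \|\chi\nabla q\|_2\lesssim\Lambda(Y+\Phi).
\end{equation}

Put $w=\chi\,g\cdot\nabla\chi$. Then $\|w\|_2\lesssim LY$. Moreover
$Dw=-\chi\nabla q\cdot\nabla\chi-\chi(g\cdot\nabla Z)\cdot\nabla\chi$, so
$\|Dw\|_2\lesssim\Lambda L(Y+\Phi)$. Calder\'on's commutator theorem
\cite{Cal} gives
$\|[\mathsf R^*,Z\cdot\nabla]\|_{L^2\to L^2}\lesssim\|\nabla Z\|_\infty$. Hence
$F:=\phi\,\mathsf R^*w$ satisfies
\[
 \|F\|_1\lesssim\Phi Y,\qquad\|DF\|_1\lesssim\Lambda\Phi(Y+\Phi).
\]
By \eqref{eq:wen}, $\frac d{dt}\|\chi g\|_2^2=4\int\nabla Z:F\,dx$. Integrate in
time, pass to Lagrangian variables and apply \eqref{eq:avg} on each trajectory.
We obtain $Y^2\lesssim1+L\Phi Y+\Phi^2$, and so $Y\lesssim L^4=N^{32\kappa}$.

The flow preserves area and has bounded speed, so
$\int_{|x|\le R}\chi^{-2}\lesssim\log N$. Now \eqref{eq:L1} follows from
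Cauchy--Schwarz, \eqref{eq:qnear} and \eqref{eq:far}.

\emph{Step 3: divergences.} Let $\zeta$ be a cutoff at scale $R$, equal to $1$
for $|x|\le R$. Then $\|\nabla(\zeta g)\|_1\lesssim R\|\nabla g\|_2+\|g\|_2
\lesssim N^6L^2$. By Bernstein's inequality and \eqref{eq:far},
\[
 |\langle\Div S,(1-\zeta)g\rangle|\lesssim KN^{-2}\|S\|_\infty
 =N^6\|S\|_\infty .
\]
This proves \eqref{eq:div}.
\end{proof}

\begin{corollary}[pointwise estimate]\label{cor:sup}
Let $W=V+V'$, $F$ and $\nabla\pi$ be bounded fields on $[t_1,t_0]\times\R^2$,
with $V,V'$ continuous, $\Div V=0$, and
\[
 \partial_tW+\Div(W\otimes Z^-)=F-\nabla\pi .
\]
Then, for large $N$ and $K=N^8$,
\[
 \|P_NV(t_0)\|_\infty\lesssim N^{33\kappa}\Big(\|W(t_1)\|_\infty
 +\sup_t\|F_K\|_\infty+\Lambda\sup_t\|V'_K\|_\infty\Big)
 +\sup_t\|W\|_{C^{-1/8}} .
\]
\end{corollary}

\begin{proof}
We have $DW_K=F_K-\nabla\pi_K-\Div\Str_K(W,Z^-)$. Pair this with the packet
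$g$. Both $\langle\nabla\pi_K,g\rangle$ and $\langle V_K,\nabla q\rangle$
vanish, as one sees with a cutoff, using $g,\nabla q\in L^1$ and $q\in L^2$.
Therefore
\[
 \frac d{dt}\langle W_K,g\rangle=\langle F_K,g\rangle
 -\langle V'_K,\nabla q\rangle-\langle\Div\Str_K(W,Z^-),g\rangle .
\]
By \eqref{eq:cet},
$\|\Str_K(W,Z^-)\|_\infty\lesssim N^{-7+8\eps}\|W\|_{C^{-1/8}}$. Also
$\langle V_K(t_0),g(t_0)\rangle=e\cdot P_NV(t_0,x_0)$. Integrate from $t_1$ to
$t_0$ and apply Proposition~\ref{prop:packet}.
\end{proof}

\section{Propagation of H\"older Regularity}\label{sec:apriori}

In this section the solution $Z^\pm$ is smooth, but the constants depend only on
H\"older norms. Statements about $Z^+$ also hold for $Z^-$, by the symmetry
$B\mapsto-B$. We consider the linear equation
\begin{equation}\label{eq:lin}
 \partial_tf+\Ler\Div(f\otimes Z^-)=F,\qquad\Div f=0,
\end{equation}
of which $Z^+$ is a solution with $F=0$. It is a transport equation perturbed by
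the operator $\Com_{Z^-}$ of order zero, so it is well posed for smooth data.

\begin{proposition}[a linear estimate with quadratic loss]\label{prop:linear}
Let $Z^\pm\in\Cl_\beta(M,T)$ be smooth, with $\|Z^\pm(0)\|_{C^\alpha}\le M$ and
$1-\eps^2\le\alpha<1$. If $f$ is a smooth solution of \eqref{eq:lin} on
$[t_1,T]$ with $F=0$, then for $0<s<1$,
\[
 \sup_t\|f(t)\|_{C^{s-748\eps^2}}\lesssim\|f(t_1)\|_{C^s}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:H}, $(\mathrm H_\kappa)$ holds with $\kappa=11\eps^2$. Note
that $68\kappa=748\eps^2<\eps$.

\emph{Step 1: bounded data.} We show that smooth solutions of \eqref{eq:lin},
with any source $F$, satisfy
\begin{equation}\label{eq:step1}
 \sup_t\|f\|_{C^{-33\kappa}}\lesssim m:=\|f(t_1)\|_\infty+\sup_t\|F\|_\infty .
\end{equation}
Let $u(t)=\sup_{[t_1,t]}\|f\|_{C^{-1/8}}$. Corollary~\ref{cor:sup} with $V'=0$
gives $\|f(t)\|_{C^{-33\kappa}}\lesssim m+u(t)$; bounded frequencies are covered
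by $u(t)$. The equation and \eqref{eq:neg} give
$\|f(t)\|_{C^{-9/8}}\lesssim m+\int_{t_1}^tu$. Interpolating, we get
$u(t)\le\frac12u(t)+C(m+\int_{t_1}^tu)$. Gronwall's inequality proves
\eqref{eq:step1}.

\emph{Step 2: the derivative along the field.} Now let $F=0$ and put
\[
 \mathcal N:=\|f(t_1)\|_{W^{1,\infty}}+\sup_t\|f\|_{C^\beta}.
\]
Apply Lemma~\ref{lem:ident}(iii) to the unmollified fields, for which $r=0$. The
field $G=B\cdot\nabla f+\Com_Bf$ solves \eqref{eq:lin} with source
$[\Com_{Z^-},\Com_B]f$. By \eqref{eq:com}, this source and $\Com_Bf$ are
$O(\mathcal N)$ in $L^\infty$. So \eqref{eq:step1} gives
$\|B\cdot\nabla f\|_{C^{-33\kappa}}\lesssim\mathcal N$. By \eqref{eq:cet},
\begin{equation}\label{eq:tan}
 \|B_K\cdot\nabla f_K\|_\infty\lesssim K^{33\kappa}\mathcal N
 \qquad\text{for every }K .
\end{equation}

\emph{Step 3: the vorticity.} Let $N$ be large. This time take $K=N^2$, and use
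the notation of Section~\ref{sec:packets}. Then
\[
 Df_K=-(\Com_{Z^-}f)_K+h,\qquad h=-\Div\Str_K(f,Z^-),\qquad
 \|h\|_\infty\lesssim K^{-1+2\eps}\mathcal N .
\]
The term $\Com_{Z^-}f$ is a gradient, of size $O(\mathcal N)$ in $C^{1-2\eps}$.
It follows that $|D(\Bs\cdot\nabla f_K)|\lesssim\Lambda^2\mathcal N$. By
\eqref{eq:avg} and \eqref{eq:tan}, the integral of the first two terms on the
right of \eqref{eq:vort}, along any trajectory, is
$O(K^{34\kappa}\mathcal N)$.

To treat the term $\curl h$, let $\chi$ solve $D\chi=0$ with
$\chi(t_0)=|\Bs(t_0)|\,k_N(\cdot-x_0)$. Proposition~\ref{prop:poly}(i) and area
preservation give $\|\chi\|_1\lesssim1$ and $\|\nabla\chi\|_1\lesssim LN$. Hence
\[
 \Big|\int\frac\chi{|\Bs|}\curl h\,dx\Big|
 \lesssim K^{-1+2\eps}(LN+\Lambda)\mathcal N\lesssim\mathcal N .
\]
Multiply \eqref{eq:vort}, with $g=f_K$, by $\chi$ and integrate over
$[t_1,t_0]\times\R^2$. We obtain
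\[
 |P_N\curl f(t_0,x_0)|\lesssim K^{34\kappa}\mathcal N=N^{68\kappa}\mathcal N .
\]
As $\Div f=0$, this gives $\sup_t\|f\|_{C^{1-68\kappa}}\lesssim\mathcal N$. Since
$\beta<1-68\kappa$, the $C^\beta$ norm in $\mathcal N$ can be absorbed by
interpolation with \eqref{eq:step1}. Thus
\begin{equation}\label{eq:step3}
 \sup_t\|f\|_{C^{1-68\kappa}}\lesssim\|f(t_1)\|_{W^{1,\infty}} .
\end{equation}

\emph{Step 4: interpolation.} To estimate $P_Nf(t)$, split the datum into its
frequencies above and below $N$. Apply \eqref{eq:step1} to the first part and
\eqref{eq:step3} to the second. This gives
$\|P_Nf(t)\|_\infty\lesssim N^{68\kappa-s}\|f(t_1)\|_{C^s}$.
\end{proof}

\begin{corollary}[a priori estimate]\label{cor:apriori}
Let $1-10^{-6}\le\alpha<1$ and $\alpha_1:=1-750(1-\alpha)$. If
$Z^\pm\in\Cl_{\beta_0}(M,T)$ is smooth and $\|Z^\pm(0)\|_{C^\alpha}\le M$, then
\[
 \sup_t\|Z^\pm\|_{C^{\alpha_1}}\le C(\alpha,M,T).
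\]
\end{corollary}

\begin{proof}
Let $\sqrt{1-\alpha}\le\eps\le10^{-3}$. Apply Proposition~\ref{prop:linear} to
$f=Z^+$ with $s=\alpha$, and likewise to $Z^-$. A bound in $C^{1-\eps}$ then
implies a bound in $C^{1-750\eps^2}$, and $750\eps^2\le\frac34\eps$. Starting
from $\eps=10^{-3}$, we reach $\eps=\sqrt{1-\alpha}$ in finitely many steps. One
more step gives the claim.
\end{proof}

We recall the classical local theory. Smooth divergence-free data give a unique
smooth solution of \eqref{eq:weak} for a short time, and this solution continues
as long as $\|Z^\pm\|_{W^{1,\infty}}$ stays bounded. This follows from the usual
iteration of the transport equations $\mathcal A^\mp Z^\pm=-\Com_{Z^-}Z^+$ in
H\"older spaces; see \cite[Chapter~7]{BCD} and \cite{MY}.

\begin{corollary}[persistence of smoothness]\label{cor:smooth}
Let $T<\infty$. A smooth solution on $[0,T)$ that belongs to
$\Cl_{\beta_0}(M,T')$ for every $T'<T$ extends smoothly beyond $T$.
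\end{corollary}

\begin{proof}
In this proof constants may depend on the smooth data, but not on $T'$. By
Lemma~\ref{lem:ident}(iii), $G=B\cdot\nabla Z^++\Com_BZ^+$ solves \eqref{eq:lin}
with source $[\Com_{Z^-},\Com_B]Z^+$. By \eqref{eq:com} this source is bounded in
$C^{1/2}$. Duhamel's formula and Proposition~\ref{prop:linear} bound $G$ in
$C^{1/4}$. Hence $B\cdot\nabla Z^+$ is bounded, and so is $B\cdot\nabla Z^-$.

For a planar divergence-free field,
$|\nabla Z^\pm|\lesssim|\curl Z^\pm|+|B\cdot\nabla Z^\pm|$ pointwise. So
\eqref{eq:vort}, for the unmollified fields, gives
\[
 \Big|\mathcal A^\mp\Big(\frac{\curl Z^\pm}{|B|}\Big)\Big|
 \lesssim|\nabla Z^\mp|\lesssim1+|\curl Z^\mp| .
\]
By Gronwall's inequality both vorticities are bounded. Therefore $Z^\pm$ are
uniformly Lipschitz on $[0,T)$.
\end{proof}

\section{Uniqueness and Existence}\label{sec:final}

\subsection{Eulerian uniqueness}

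\begin{proposition}[uniqueness of H\"older solutions]\label{prop:unique}
Let $Z^\pm\in\Cl_{\beta_0}(M,T)$. Every weak solution
$\tilde Z^\pm\in L^\infty(0,T;C^{\beta_0})$ with the same data equals $Z^\pm$.
\end{proposition}

\begin{proof}
Take $\beta=\beta_0$ and $\mu=\frac23$. It suffices to prove equality for a short
time, since we can then restart from any time up to which the solutions agree.
By continuity, after increasing $M$, both solutions belong to $\Cl_\beta(M,T)$
for small $T\le1$. Write $\delta$ for the difference of corresponding
quantities, with $\delta\psi(0)=0$.

Let $\eta_t$ be the flow of $\tilde v$ composed with the inverse of the flow of
$v$. It is an area-preserving homeomorphism. If $X$ and $\tilde X$ are strings
with the same initial curve, then $\eta_t(X(t,\theta))=\tilde X(t,\theta)$. Set
\[
 \mathcal D:=\sup_t\sum_\pm\|\delta Z^\pm\|_{C^{-1/8}},\qquad
 \Xi:=\sup_{t,x}|\eta_t(x)-x| .
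\]
The difference satisfies
\begin{equation}\label{eq:diff}
 \partial_t\delta Z^\pm+\Ler\Div\big(\delta Z^\pm\otimes Z^\mp
 +\tilde Z^\pm\otimes\delta Z^\mp\big)=0 .
\end{equation}
By \eqref{eq:neg} and interpolation,
\begin{equation}\label{eq:dtime}
 \|\delta Z^\pm(t)-\delta Z^\pm(t')\|_{C^{-1/8-\lambda}}
 \lesssim\mathcal D\,|t-t'|^\lambda,\qquad0\le\lambda\le1 .
\end{equation}

\emph{Step 1: the flows.} We show that $\Xi\lesssim\mathcal D$. We apply
Proposition~\ref{prop:two} to strings with the same initial curve, for which
$e_\xi(0)=0$. First,
$\nabla\delta p=\Com_{Z^-}\delta Z^++\Com_{\tilde Z^+}\delta Z^-$, so
\eqref{eq:com} gives $\|\nabla\delta p\|_{C^{\mu-1}}\lesssim\mathcal D$.

Next, $H=\delta\psi(t,X)+\text{const}$. Let
$\mathsf T=-(1-P_1)\Delta^{-1}\curl$, which annihilates gradients. Then
\[
 \delta\psi=\tfrac12\mathsf T\delta Z^+-\tfrac12\mathsf T\delta Z^-
 +P_1\delta\psi .
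\]
By \eqref{eq:diff} and the equation for $\psi$,
\begin{align*}
 \mathcal A^\mp\mathsf T\delta Z^\pm
 &=-[\mathsf T,Z^\mp\cdot\nabla]\delta Z^\pm
   -\mathsf T(\delta Z^\mp\cdot\nabla\tilde Z^\pm),\\
 \mathcal A^-P_1\delta\psi
 &=-P_1(\delta v\cdot\tilde B^\perp+v\cdot\delta B^\perp)
   +Z^-\cdot P_1\delta B^\perp .
\end{align*}
Each term on the right is bilinear in a solution and a difference. By
\eqref{eq:neg}, it is bounded from $C^\nu\times C^s$ to $C^{\nu+s}$ when
$-\nu<s<0$. The choice $(\nu,s)=(\beta,-\frac18)$ bounds it by $C\mathcal D$ in
$C^\mu_x$. The choices $(\beta-\mu,-\frac18)$ and $(\beta,-\frac18-\mu)$ are
allowed because $\beta>\mu+\frac18$. With \eqref{eq:time} and \eqref{eq:dtime},
they give the same bound in $C^\mu_t$.

Along $X$, the operators $\mathcal A^+$ and $\mathcal A^-$ become $\partial_a$
and $\partial_b$. So each of the three parts of $H$ has one null derivative of
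size $O(\mathcal D)$ in $C^\mu(\Delta)$. Hence $[H]_2\lesssim\mathcal D$, and
Proposition~\ref{prop:two} gives $|\xi|\lesssim\mathcal D$ on $\Delta$. Since
every point of $[0,T]\times\R^2$ lies on a string, and we may translate
$\theta$, we obtain $\Xi\lesssim\mathcal D$.

\emph{Step 2: composition with $\eta$.} For $0<\nu<1$ and every $K$,
\begin{equation}\label{eq:comp}
 \|(f\circ\eta_t-f)_K\|_\infty\lesssim K^{1-\nu}\,\Xi\,\|f\|_{C^\nu}.
\end{equation}
If $\Xi\ge K^{-1}$, this follows from $\Xi^\nu\le K^{1-\nu}\Xi$. Otherwise, area
preservation gives
\[
 (f\circ\eta_t-f)_K(x)=\int\big[\varphi_K(x-\eta_t^{-1}y)-\varphi_K(x-y)\big]
 \big(f(y)-f(x)\big)\,dy .
\]
The bracket is $O(K^3\Xi\langle K(x-y)\rangle^{-4})$, and \eqref{eq:comp}
follows.

\emph{Step 3: a gain of regularity.} Put $W=\tilde Z^+\circ\eta-Z^+$. Along a
string, $W=\xi_a$. By \eqref{eq:wave}, the derivative of $W$ along each
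trajectory of $Z^-$ is $\nabla p-(\nabla\tilde p)\circ\eta$. The flow of $Z^-$
preserves area, so in distributions
\[
 \partial_tW+\Div(W\otimes Z^-)=F-\nabla\delta p,\qquad
 F:=\nabla\tilde p-(\nabla\tilde p)\circ\eta,\qquad W(0)=0 .
\]
Split $W=V+V'$ with $V=\delta Z^+$ and $V'=\tilde Z^+\circ\eta-\tilde Z^+$. By
\eqref{eq:comp}, \eqref{eq:pressure} and Step 1,
\[
 \|V'_K\|_\infty\lesssim K^\eps\mathcal D,\qquad
 \|F_K\|_\infty\lesssim K^{2\eps}\mathcal D,\qquad
 \|W\|_{C^{-1/8}}\lesssim\mathcal D .
\]
Corollary~\ref{cor:sup} with $\kappa=\eps$ gives
$\|P_N\delta Z^+\|_\infty\lesssim N^{49\eps}\mathcal D$. The same holds for
$\delta Z^-$. Since $49\eps<\frac1{16}$,
\[
 \sup_t\|\delta Z^\pm\|_{C^{-1/16}}\lesssim\mathcal D .
\]

\emph{Step 4: conclusion.} By \eqref{eq:dtime},
$\|\delta Z^\pm\|_{C^{-9/8}}\lesssim T\mathcal D$. Interpolating with Step 3
gives $\mathcal D\lesssim T^{1/17}\mathcal D$, with a constant that is uniform
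for $T\le1$. Hence $\mathcal D=0$ for small $T$.
\end{proof}

\begin{corollary}[uniform stability]\label{cor:stab}
Let $Z^{\pm,j},\tilde Z^{\pm,j}\in\Cl_{\beta_0}(M,T_j)$, with $T_j$ bounded. If
the difference of their data tends to zero uniformly, then
$\sup_{t\le T_j}\|Z^{\pm,j}-\tilde Z^{\pm,j}\|_\infty\to0$.
\end{corollary}

\begin{proof}
Suppose that, along a subsequence, the difference stays away from zero at points
$(t_j,x_j)$. Translate in space so that $x_j=0$, and assume $t_j\to t_\infty$. By
\eqref{eq:pressure} the solutions are uniformly H\"older in $(t,x)$, so
$t_\infty>0$. A further subsequence converges locally uniformly on
$[0,t_\infty)\times\R^2$. The limits solve \eqref{eq:weak}, because the
low-frequency kernel of $\Ler\Div$ is integrable. They obey the same bounds and
have the same data, but differ near $(t_\infty,0)$. This contradicts
Proposition~\ref{prop:unique}.
\end{proof}

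\subsection{Existence and continuation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Note that $\beta_0\le\alpha'<\alpha_1$. Suppose that
$Z^\pm\in\Cl_{\beta_0}(M,T)$ has the given data. We allow $T=0$, in which case
this is only a condition on the data. Let $Z^{\pm,j}_0$ be smooth
divergence-free fields, bounded by $M'$ in $C^\alpha$, that converge uniformly
to the data. Let $Z^{\pm,j}$ be the corresponding smooth solutions.

\emph{Claim.} There is $\delta=\delta(\alpha,M,M',T)>0$ such that, for large
$j$, the solutions $Z^{\pm,j}$ belong to $\Cl_{\beta_0}(2M,T+\delta)$ and are
uniformly bounded in $C^{\alpha_1}$.

Let $T_j\le T+1$ be the supremum of the times $t$ for which $Z^{\pm,j}$ exists
and belongs to $\Cl_{\beta_0}(2M,t)$. For large $j$ it is positive, because the
data converge in $C^{\beta_0}$. By Corollary~\ref{cor:smooth}, the solution is
smooth beyond $T_j$. So if $T_j<T+1$, one of the bounds defining the class is
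attained at $T_j$.

Corollary~\ref{cor:apriori} bounds $Z^{\pm,j}$ in $C^{\alpha_1}$ on $[0,T_j]$,
uniformly in $j$. With \eqref{eq:time}, this gives a common modulus of
continuity in time, with values in $C^{\beta_0}$. By Corollary~\ref{cor:stab},
$Z^{\pm,j}-Z^\pm\to0$ uniformly for $t\le\min(T,T_j)$. The $C^{\alpha_1}$ bound
makes the high frequencies uniformly small in $C^{\beta_0}$. Hence, on that
interval,
\[
 \|Z^{\pm,j}\|_{C^{\beta_0}}\le M+o(1),\qquad|B^j|\ge M^{-1}-o(1).
\]
By the modulus of continuity, neither bound of $\Cl_{\beta_0}(2M,\cdot)$ can be
attained within a fixed time $\delta$ after $\min(T,T_j)$. So
$T_j\ge T+\delta$, which proves the claim.

Apply the claim to mollifications of the data. By Corollary~\ref{cor:stab}, the
sequence $Z^{\pm,j}$ is uniformly Cauchy on $[0,T+\delta]$. Its limit is a weak
solution that extends $Z^\pm$ and is bounded in $C^{\alpha_1}$. By
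\eqref{eq:time} it is continuous in time with values in $C^{\alpha'}$.

Taking $T=0$ gives existence and the lower bound on the lifespan. Let $T_*$ be
the supremum of the times $T$ for which some $\Cl_{\beta_0}(M,T)$ contains a
solution with the given data. These solutions agree by
Proposition~\ref{prop:unique}. This proves clauses (1) and (3), and clause (2)
is Lemma~\ref{lem:strings}.

The number $\delta$ is uniform for bounded $T$. So if $T_*<\infty$, the bounds
cannot hold with a fixed $M$ on all of $[0,T_*)$. This is the first part of
clause (5). The second part is Corollary~\ref{cor:smooth}.

For clause (4), fix $T<T_*$. The claim holds for every approximating sequence.
Hence all smooth data that are bounded by $M'$ in $C^\alpha$, and uniformly close
enough to $(v_0,B_0)$, give solutions in $\Cl_{\beta_0}(2M,T)$ with a common
$C^{\alpha_1}$ bound. By mollification and Corollary~\ref{cor:stab}, the same is
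true for $C^\alpha$ data. Corollary~\ref{cor:stab} then gives uniform convergence
of the solutions. Interpolation upgrades this to convergence in
$C([0,T];C^{\alpha'})$.
\end{proof}

\section{List of Symbols}

\begin{center}\small
\begin{tabular}{lll}
\hline
\emph{symbol}&\emph{meaning}&\emph{introduced}\\ \hline
$Z^\pm,\ \mathcal A^\pm$&Els\"asser fields and Alfv\'en derivatives&\S1\\
$\Cl_\beta(M,T)$&solutions bounded in $C^\beta$, $\beta=1-\eps$, with $|B|\ge1/M$&\S1\\
$\Com_Z,\ \Str_K$&commutators with $\Ler$ and with $P_{\le K}$&\S\ref{sec:strings}\\
$\psi,\ X,\ (a,b)$&flux function, string, null coordinates&\S\ref{sec:strings}\\
$[f]_1,\ [f]_2,\ e_f$&H\"older, rectangular and data seminorms&\S\ref{sec:two}\\
$Z,\ \Bs,\ D,\ r$&truncated fields, their transport operator, induction error&\S\ref{sec:packets}\\
$\Lambda,\ L$&pointwise size $K^\eps$ and averaged size $K^\kappa$ of $\nabla Z$&\S\ref{sec:packets}\\
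$\eta,\ \Xi,\ \mathcal D$&relative flow, its displacement, size of the difference&\S\ref{sec:final}\\ \hline
\end{tabular}
\end{center}

\end{document}
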